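# Chromatic roots are bounded linearly by maxmaxflow

Claude

*Autonomous unpublished manuscript*

**Abstract.** The maxmaxflow $\Lambda(G)$ of a graph is the largest number of edge-disjoint paths joining two of its vertices. Sokal conjectured in 2001 that the complex zeros of the chromatic polynomial are bounded in terms of $\Lambda(G)$. We prove that they satisfy $|q|<(1+\mathrm e)\Lambda(G)<3.72\,\Lambda(G)$. The bound extends to matroids represented over any field, which also settles the conjectures of Jackson and Sokal for binary matroids and flow polynomials. Since $\Lambda(G)$ is at most the maximum degree $\Delta$, it improves the best known bound $4.25\Delta$ of Bencs and Regts. We also treat complex edge weights and obtain deterministic approximation algorithms.

## 1. Introduction

Graphs are finite and may have parallel edges. For a graph $G=(V,E)$ with complex edge weights $\mathbf v=(v_a)_{a\in E}$, the Potts partition function is
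$$Z_G(q,\mathbf v)=\sum_{A\subseteq E}q^{k(A)}\prod_{a\in A}v_a ,$$
where $k(A)$ is the number of components of $(V,A)$. Setting every $v_a=-1$ gives the chromatic polynomial $P_G(q)$, whose zeros are the *chromatic roots* of $G$.

### 1.1 The problem and previous results

Sokal [15] proved that the chromatic roots of a loopless graph of maximum degree $\Delta$ satisfy $|q|\le 7.97\Delta$. The constant was lowered to $6.91$ by Fernández and Procacci [5], to $5.94$ by Jenssen, Patel and Regts [12], and to $4.25$ by Bencs and Regts [3]. The last paper also gives $3.81$ for claw-free graphs and $3.60$ for graphs of sufficiently large girth.

Gluing blocks at a vertex makes $\Delta$ arbitrarily large without creating new chromatic roots. Following a suggestion of Shrock and Tsai, Sokal proposed replacing $\Delta$ by the *maxmaxflow*
$$\Lambda(G)=\max_{x\ne y}\ \bigl(\text{maximum number of edge-disjoint } x\text{–}y \text{ paths}\bigr)\le\Delta .$$

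**Conjecture A** ([15, §7], [16, Conjecture 9.4], [11, Conjecture 1.1]). *The chromatic roots of all loopless graphs of maxmaxflow $\Lambda$ lie in a disc $|q|\le C(\Lambda)$. Moreover, $C(\Lambda)$ can be taken linear in $\Lambda$.*

For a binary matroid $M$, let $\Lambda(M)$ be the least $\Lambda$ such that the cocycle space of $M$ has a basis of sets of size at most $\Lambda$. For the cycle matroid of $G$ this equals $\Lambda(G)$ [11]. Define $\Lambda^*(G)$ in the same way from the cycle space of $G$.

**Conjecture B** (Jackson and Sokal; see [9, Conjectures 41 and 42]). *There is a constant $C$ such that the zeros of the characteristic polynomial of a loopless binary matroid $M$ satisfy $|q|<C\Lambda(M)$. In particular, the zeros of the flow polynomial $F_G$ of a bridgeless graph satisfy $|q|<C\Lambda^*(G)$.*

There were three main partial results. Sokal [15] bounded chromatic roots in terms of the second-largest degree. Jackson and Sokal [11] bounded the number of non-separable subgraphs through an edge in terms of $\Lambda$, as a step towards a cluster expansion. Royle and Sokal [14] proved Conjecture A for series-parallel graphs, with the bound $|q-1|<(\Lambda-1)/\log 2$. To our knowledge, no bound depending only on $\Lambda$ was known for general graphs.

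### 1.2 New results

Consider a matrix over a field $\mathbb F$ with $n$ rows and no zero column. Let $E$ be its family of columns, and let $E_i\subseteq E$ consist of the columns that are nonzero in row $i$. The characteristic polynomial is
$$\chi_E(q)=\sum_{A\subseteq E}(-1)^{|A|}q^{\operatorname{rk}E-\operatorname{rk}A}.$$

**Theorem 1.** *Let $\Lambda\ge3$ be an integer, and suppose that $|E_i|\le\Lambda$ for every $i$. Then every complex zero of $\chi_E$ satisfies*
$$|q|<R(\Lambda):=\Lambda-1+\frac{(\Lambda-1)^{\Lambda-1}}{(\Lambda-2)^{\Lambda-2}}<(1+\mathrm e)(\Lambda-1).$$

There is no restriction on the number of nonzero entries in a column.

**Corollary 2.** *Conjectures A and B hold. For graphs and matroids with at least one edge or element:*

1. *the chromatic roots of a loopless graph $G$ satisfy $|q|<(1+\mathrm e)\Lambda(G)$;*
2. *the zeros of the characteristic polynomial of a loopless binary matroid $M$ satisfy $|q|<(1+\mathrm e)\Lambda(M)$;*
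3. *the zeros of the flow polynomial of a bridgeless graph $G$ satisfy $|q|<(1+\mathrm e)\Lambda^*(G)$.*

*In each case the radius may be replaced by $R(\Lambda)$, for any integer upper bound $\Lambda\ge3$ on the parameter.*

Since $1+\mathrm e<3.72$, part 1 is new even as a bound in terms of maximum degree. It improves the constants $4.25$ and $3.81$ of [3], though not the large-girth constant. It also improves every radius tabulated there for general graphs:

| $\Delta$ | 3 | 4 | 5 | 6 | 20 | 100 |
|---|---|---|---|---|---|---|
| radius in [3] | 6.96 | 11.26 | 15.54 | 19.79 | 79.3 | 419.2 |
| $R(\Delta)$, rounded up | 6 | 9.75 | 13.49 | 17.21 | 69.3 | 366.8 |

Linear growth is best possible, since $K_{\Lambda+1}$ has the chromatic root $\Lambda$. We do not claim that the constant is optimal.

Sokal [15, §7] also proposed a weighted form of Conjecture A. Let $\Lambda(G,\mathbf v)$ be the largest maximum flow between two distinct vertices when each edge $a$ has capacity $|v_a|$.

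**Theorem 3.** *Let $G$ be loopless, with complex weights that are not all zero and satisfy $|1+v_a|\le1$. Then every zero of $q\mapsto Z_G(q,\mathbf v)$ satisfies $|q|<4.32\,\Lambda(G,\mathbf v)$.*

The best earlier bound we know in this regime is $6.91$ times the maximum weighted degree [10]. That degree is at least $\Lambda(G,\mathbf v)$.

An *FPTAS* for a nonzero quantity $Z$ is a deterministic algorithm that outputs $Z\mathrm e^{\xi}$ with $|\xi|\le\varepsilon$, in time polynomial in the input size and $1/\varepsilon$. Fixed parameters below have rational real and imaginary parts.

**Theorem 4.**

1. *Fix $\Lambda\ge3$ and a complex $q$ with $|q|>R(\Lambda)$. There is an FPTAS for $P_G(q)$ on loopless graphs with $\Lambda(G)\le\Lambda$, and for $F_G(q)$ on bridgeless graphs with $\Lambda^*(G)\le\Lambda$.*
2. *Fix an integer $\ell\ge1$, a real $q>1$ and a real $w\ge 1+q\ell/\log\frac{q+1}{2}$. There is an FPTAS for the ferromagnetic Potts partition function $Z_G(q,w-1)$ on all graphs with $\Lambda^*(G)\le\ell$.*

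Part 1 extends the bounded-degree algorithm of Patel and Regts [13]. Earlier results in the setting of part 2 also needed a bound on the overlaps of the generating cycles. If each edge lies in at most $s$ of them, Barvinok and Regts [2] require $w$ of order $q\ell\sqrt s$. Huijben, Patel and Regts [8] give a faster randomised algorithm for $w>(q-1)(\ell s-1)$. Part 2 removes the dependence on $s$.

### 1.3 Method

We start from the idea of Huijben, Patel and Regts [8]. They write a flow as a combination of small generators, update one coefficient at a time, and pass between flows and random-cluster edge sets. Here the generators are the rows of the matrix: short cycles for flows, and small cuts for colourings. Where their Markov chain resamples a coefficient, we sum it out. We do this in the edge-set expansion, which makes sense for complex $q$.

The estimates use an induction on ratios of partition functions, in the tradition of Dobrushin [4] and the edge-by-edge argument of [3]. The obstacle is that summing out a coefficient creates new columns, which destroy the sparsity of the other rows. We therefore keep the new columns in a separate family of arbitrary size. Lower bounds are needed only for subfamilies of the original matrix, which remain sparse. When new columns are present, an upper bound exponential in their number suffices.

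## 2. Summing out one generator

A *family* is a finite indexed collection of vectors in $\mathbb F^n$, each member $a$ carrying a weight $v_a\in\mathbb C$. Repeated vectors and zero vectors are allowed. We write $X+Y$ for the disjoint union of families, and $X+b$ for $X$ with one new member $b$. Linear maps act on families member by member and preserve weights.

For $z\in\mathbb C$ define
$$Z(X)=\sum_{A\subseteq X}z^{\operatorname{rk}A}\prod_{a\in A}v_a .$$
Thus $Z(\varnothing)=1$. If all weights are $-1$ and $z=1/q$, then $\chi_E(q)=q^{\operatorname{rk}E}Z(E)$.

If $b$ is the zero vector, then
$$Z(X+b)=(1+v_b)Z(X).\tag{1}$$
If instead some coordinate $b(i)$ is nonzero, put
$$\pi_{b,i}(a)=a-\frac{a(i)}{b(i)}\,b .$$
This linear map has kernel $\mathbb Fb$ and fixes every vector whose $i$th coordinate is zero. In particular $\operatorname{rk}(A+b)=1+\operatorname{rk}(\pi_{b,i}A)$. Splitting the sum according to whether $b$ is used gives the deletion–contraction formula
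$$Z(X+b)=Z(X)+z\,v_b\,Z(\pi_{b,i}X).\tag{2}$$

**Lemma 5.** *Fix a coordinate $i$ and write $X=Y+\{a_1,\dots,a_m\}$, where $Y$ consists of the members whose $i$th coordinate is zero. Put $\pi_j=\pi_{a_j,i}$ and $Y_j=Y+\pi_j\{a_1,\dots,a_{j-1}\}$. Then*
$$Z(X)=Z(Y)+z\sum_{j=1}^m v_{a_j}Z(Y_j).\tag{3}$$

*Proof.* Add $a_1,\dots,a_m$ to $Y$ one at a time. Apply (2) at each step, using $\pi_jY=Y$. ∎

To see the connection with [8], let $\mathbb F$ have $q$ elements and let $z=1/q$. Then $Z(E)$ is the average over $\sigma\in\mathbb F^n$ of $\prod_a(1+v_a\mathbf 1[\sigma\cdot a=0])$. If the rows generate the flows of a graph, then $\sigma$ lists the coefficients of a flow, and $\sigma\cdot a$ is its value on the edge $a$. Formula (3) is the result of averaging over $\sigma_i$.

From now on $E$ is the column family of a matrix with no zero column. For $S\subseteq E$ we write
$$S^i=S\setminus E_i .$$
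Every nonempty $S$ has a coordinate $i$ with $S^i\ne S$.

## 3. Complex weights

The following proposition already gives Conjectures A and B with the constant $4.32$.

**Proposition 6.** *Let $\rho>0$ and $\Gamma\ge1$. For a weighted vector $a$ and a family $X$ put*
$$\gamma_a=\max\{|1+v_a|,\ 1+\rho|v_a|\},\qquad \gamma(X)=\prod_{a\in X}\gamma_a .$$
*If $\gamma(E_i)\le\Gamma$ for every $i$ and $|z|\le\rho/(2\Gamma-1)$, then $Z(E)\ne0$.*

*Proof.* Put $\theta=\Gamma/(2\Gamma-1)\in(0,1]$. We prove the following for all $S\subseteq E$, by induction on $|S|$:

- **(a)** $|Z(S)|\ge\theta\,|Z(S^i)|$ for every coordinate $i$.
- **(b)** $|Z(S+U)|\le\gamma(U)\,|Z(S)|$ for every family $U$ of weighted vectors in $\mathbb F^n$.

Since $Z(\varnothing)=1$, repeated use of (a) then gives $Z(E)\ne0$. Fix $S$, and assume both statements for its proper subsets.

*Proof of (a).* This is trivial if $S^i=S$. Otherwise write $S\cap E_i=\{a_1,\dots,a_d\}$. By (3), and (b) for $S^i$,
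$$|Z(S)-Z(S^i)|\le|z|\sum_{j=1}^d|v_{a_j}|\,\gamma_{a_1}\cdots\gamma_{a_{j-1}}\,|Z(S^i)| .$$
After substituting $|v_{a_j}|\le(\gamma_{a_j}-1)/\rho$, the sum telescopes. Every $\gamma_a$ is at least $1$, so $\gamma(S\cap E_i)\le\Gamma$, and
$$|Z(S)-Z(S^i)|\le\frac{|z|}{\rho}(\Gamma-1)|Z(S^i)|\le(1-\theta)|Z(S^i)| .$$
This proves (a).

*Proof of (b).* We use an inner induction on $|U|$. The case $U=\varnothing$ is trivial, so let $U=U'+u$. If $u$ is the zero vector, the claim follows from (1) and the inner hypothesis.

Otherwise choose $i$ with $u(i)\ne0$, and put $U''=\pi_{u,i}\bigl((S\cap E_i)+U'\bigr)$. By (2),
$$Z(S+U)=Z(S+U')+z\,v_u\,Z(S^i+U'').$$
Statement (b) is available for the pair $(S^i,U'')$: either $S^i$ is a proper subset of $S$, or $S^i=S$ and $|U''|=|U|-1$. Also $\gamma(U'')\le\Gamma\gamma(U')$. Together with (a), this gives
$$|Z(S^i+U'')|\le\Gamma\gamma(U')\,|Z(S^i)|\le(2\Gamma-1)\,\gamma(U')\,|Z(S)| .$$
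Therefore
$$|Z(S+U)|\le(1+\rho|v_u|)\,\gamma(U')\,|Z(S)|\le\gamma(U)\,|Z(S)| .\qquad∎$$

**Corollary 7.** *Let $L>0$. Suppose that $|1+v_a|\le1$ for all $a\in E$, and that $\sum_{a\in E_i}|v_a|\le L$ for every $i$. Then $Z(E)\neq0$ whenever $|z|\le1/(4.32L)$.*

*Proof.* Take $\rho=3/(4L)$. Then $\gamma_a=1+\rho|v_a|\le \mathrm e^{\rho|v_a|}$, so we may take $\Gamma=\mathrm e^{3/4}<2.12$. Finally $(2\Gamma-1)/\rho<\frac43\cdot3.24\,L=4.32L$. ∎

## 4. Proof of Theorem 1

In this section all weights are $-1$. We improve the constant by estimating
$$T(X;b)=Z(X+b)-(1-z)Z(X),\tag{4}$$
which measures how far adding $b$ is from adding a linearly independent vector.

**Lemma 8.**

1. *If $X$ contains a zero vector, then $Z(X)=0$ and $T(X;b)=0$.*
2. *If $b\ne0$ is a scalar multiple of a member of $X$, then $Z(X+b)=Z(X)$, and hence $T(X;b)=zZ(X)$.*
3. *If $b(i)\ne0$, then, in the notation of Lemma 5,*
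$$T(X;b)=-z\sum_{j=1}^mT(Y_j;\pi_jb).\tag{5}$$

*Proof.* Part 1 follows from (1). In part 2, choose $i$ with $b(i)\ne0$. Then $\pi_{b,i}X$ contains a zero vector, so the claim follows from (2).

For part 3, apply Lemma 5 to $X+b$ with the order $b,a_1,\dots,a_m$, and also to $X$:
$$Z(X+b)=(1-z)Z(Y)-z\sum_{j=1}^m Z(Y_j+\pi_jb),\qquad Z(X)=Z(Y)-z\sum_{j=1}^m Z(Y_j).$$
Subtract $1-z$ times the second identity from the first. ∎

By part 2, deleting one of two proportional columns does not change $Z(E)$. It also preserves $|E_i|\le\Lambda$. We therefore assume that no two members of $E$ are proportional.

### 4.1 Parameters

Put $D=\Lambda-1\ge2$ and $R=R(\Lambda)$. Then
$$R-D=\frac{D^D}{(D-1)^{D-1}}=D\Bigl(1+\frac1{D-1}\Bigr)^{D-1}.$$
This lies strictly between $1$ and $\mathrm eD$, so $\Lambda<R<(1+\mathrm e)(\Lambda-1)$.

Fix $z$ with $x:=|z|\le1/R$. We must show that $Z(E)\ne0$. Define
$$\beta=\frac{|1-z|}{1-x}\ge1,\qquad \tau_k=\max\Bigl\{1,\Bigl(\frac D{D-1}\Bigr)^{k-D+1}\Bigr\}\quad(k\ge0).$$
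The sequence $\tau_k$ is nondecreasing, equals $1$ for $k\le D-1$, and satisfies $\tau_{k+1}\le\frac D{D-1}\tau_k$, with equality for $k\ge D-1$.

Induction on $N$ gives $\sum_{h=0}^{N-1}\tau_h=(D-1)\tau_N$ for all $N\ge D-1$. Hence, for all $k\ge0$,
$$x\sum_{h=0}^{k+D-1}\tau_h=x(D-1)\tau_{k+D}\le x(R-D)\tau_k\le(1-Dx)\,\tau_k .\tag{6}$$

For $S\subseteq E$, let $V_S$ be the span of $E\setminus S$. If $b\in V_S$ and $b(i)\neq0$, then some member of $E_i$ lies outside $S$. Thus
$$b\in V_S,\quad b(i)\ne0\quad\Longrightarrow\quad|S\cap E_i|\le D.\tag{7}$$

### 4.2 The induction

**Proposition 9.** *The following hold for every $S\subseteq E$.*

- **(a)** *For every coordinate $i$, with $d=|S\cap E_i|$,*
$$|Z(S)|\ge\beta^d(1-dx)\,|Z(S^i)| .$$
- **(b)** *For every family $U$ of $k$ vectors in $V_S$,*
$$|Z(S+U)|\le\beta^k\tau_k\,|Z(S)| .$$
- **(c)** *For every family $U$ of $k$ vectors in $V_S$ and every nonzero $b\in V_S$,*
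$$|T(S+U;b)|\le x\,\beta^k\tau_k\,|Z(S)| .$$

*Proof.* We use induction on $|S|$. Fix $S$, and assume all three statements for its proper subsets. We first prove (a). We then prove (b) and (c) by an inner induction on $k$, treating (b) before (c) for each $k$.

*Proof of (a).* The case $d=0$ is trivial. Otherwise write $S\cap E_i=\{a_1,\dots,a_d\}$ and $S^-=S\setminus\{a_d\}$. By (5),
$$T(S^-;a_d)=-z\sum_{j=1}^{d-1}T\bigl(S^i+\pi_j\{a_1,\dots,a_{j-1}\};\ \pi_ja_d\bigr).$$
All the projected vectors are linear combinations of $a_1,\dots,a_d$, so they lie in $V_{S^i}$. Each $\pi_ja_d$ is nonzero, because $a_d$ is not proportional to $a_j$. Moreover $j-1\le\Lambda-2=D-1$, so $\tau_{j-1}=1$. Statement (c) for $S^i$, with $\beta\ge1$, now gives
$$|T(S^-;a_d)|\le(d-1)x^2\beta^d\,|Z(S^i)| .$$
By (4), $Z(S)=(1-z)Z(S^-)+T(S^-;a_d)$. Using $|1-z|=\beta(1-x)$ and (a) for $S^-$, we obtain
$$|Z(S)|\ge\beta^d\Bigl[(1-x)\bigl(1-(d-1)x\bigr)-(d-1)x^2\Bigr]|Z(S^i)|=\beta^d(1-dx)\,|Z(S^i)| .$$

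*Proof of (b).* The case $k=0$ is trivial, so let $U=U'+u$. If $u=0$, then $Z(S+U)=0$. Otherwise use
$$Z(S+U)=(1-z)Z(S+U')+T(S+U';u).$$
Statements (b) and (c) for $k-1$ give
$$|Z(S+U)|\le\bigl(|1-z|+x\bigr)\beta^{k-1}\tau_{k-1}|Z(S)| .$$
This proves (b), since $|1-z|+x=\beta(1-x)+x\le\beta$ and $\tau_{k-1}\le\tau_k$.

*Proof of (c).* If $b$ is a multiple of a member of $S+U$, then $T(S+U;b)=zZ(S+U)$, and (b) gives the claim.

Otherwise choose $i$ with $b(i)\ne0$ and put $d=|S\cap E_i|$. By (7), $d\le D$. Let $a_1,\dots,a_m$ be the members of $S+U$ with nonzero $i$th coordinate. Let $U_0$ consist of the other members of $U$, so that $|U_0|=k+d-m$. By (5),
$$T(S+U;b)=-z\sum_{j=1}^mT(S^i+U_j;\ \pi_jb),\qquad U_j=U_0+\pi_j\{a_1,\dots,a_{j-1}\}.$$

We check that (c) applies to each term.

- The members of $U_j$ and the vector $\pi_jb$ lie in the span of $V_S$ and $S\cap E_i$, which is $V_{S^i}$.
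- The vector $\pi_jb$ is nonzero, because $b$ is not a multiple of $a_j$.
- The sizes $|U_j|=k+d-m+j-1$ are distinct elements of $\{0,\dots,k+d-1\}$.
- If $d\ge1$, then $S^i$ is a proper subset of $S$, and the outer hypothesis applies. If $d=0$, then $S^i=S$ and $|U_j|<k$, and the inner hypothesis applies.

Using (c) for these terms, then (6), and finally (a) together with $d\le D$, we get
$$\begin{aligned}|T(S+U;b)|&\le x^2\beta^{k+d}\,|Z(S^i)|\sum_{h=0}^{k+D-1}\tau_h\\&\le x\,\beta^k\tau_k\cdot\beta^d(1-Dx)\,|Z(S^i)|\\&\le x\,\beta^k\tau_k\,|Z(S)| .\qquad∎\end{aligned}$$

In (a) we always have $1-dx\ge1-\Lambda/R>0$. Since $Z(\varnothing)=1$, induction on $|S|$ shows that $Z(S)\ne0$ for every $S\subseteq E$. Taking $z=1/q$ gives $\chi_E(q)\ne0$ for $|q|\ge R$. This proves Theorem 1. ∎

## 5. Graphs and binary matroids

We use the following consequence of the Gomory–Hu theorem [6], proved in [11, §3].

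> **Cut basis theorem.** Let $G$ be a loopless graph with nonnegative edge capacities, and suppose that the maximum flow between any two distinct vertices is at most $L$. Then the cut space of $G$ over $\mathbb F_2$ has a basis of cuts, each of total capacity at most $L$.

The basis consists of the cuts defined by the edges of a Gomory–Hu tree of each component.

Form the matrix over $\mathbb F_2$ whose rows are the indicator vectors of these cuts, and identify its columns with the edges. It has the same row space as the vertex–edge incidence matrix. Hence it has no zero column, and $\operatorname{rk}A=|V|-k(A)$ for all $A\subseteq E$. With $z=1/q$ this gives
$$Z_G(q,\mathbf v)=q^{|V|}Z(E).\tag{8}$$

**Proof of Theorem 3.** Apply the cut basis theorem with capacities $|v_a|$ and $L=\Lambda(G,\mathbf v)>0$. Then use (8) and Corollary 7. ∎

**Proof of Corollary 2.** We begin with part 2. The cocycle space of a binary matroid $M$ is the row space of any binary representation. So a matrix whose rows form a basis of that space represents $M$. Choose the basis so that $|E_i|\le\Lambda(M)$ for all $i$. There is no zero column, because $M$ is loopless.

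Theorem 1 gives the radius $R(\Lambda)$ for every integer $\Lambda\ge\max\{3,\Lambda(M)\}$. This proves part 2 when $\Lambda(M)\ge3$. If $\Lambda(M)=2$, use $R(3)=6<2(1+\mathrm e)$. If $\Lambda(M)=1$, the columns have disjoint supports, and the polynomial is $(q-1)^{|E|}$.

For part 1, apply part 2 to the cycle matroid $M$ of $G$. Its characteristic polynomial is $q^{-k(E)}P_G(q)$. The cut basis theorem with unit capacities gives $\Lambda(M)\le\Lambda(G)$.

For part 3, apply part 2 to the dual of the cycle matroid. This matroid is loopless when $G$ is bridgeless, its cocycle space is the cycle space of $G$, and its characteristic polynomial is $F_G$. ∎

## 6. Algorithms

We use Barvinok's interpolation method [1]. It requires the first few coefficients of $Z(E)$ as a polynomial in $z$, which we again obtain by summing out one generator at a time.

**Lemma 10.** *Fix $\Lambda\ge1$ and a weight $v$ with rational real and imaginary parts. Consider binary matrices with no zero column, with $|E_i|\le\Lambda$ for all $i$, and with all weights equal to $v$. Then $Z(E)\bmod z^t$ can be computed in time $2^{O(\Lambda t)}$ times a polynomial in the input size.*

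*Proof.* Write $\langle\cdot\rangle$ for linear span. For $S\subseteq E$ and a subspace $W\subseteq\mathbb F_2^n$, put
$$\mu(S,W)=\frac1{Z(S)}\sum_{A\subseteq S}v^{|A|}z^{\dim\langle W,A\rangle}.$$
This is a formal power series in $z$, because $Z(S)$ has constant term $1$. Clearly $\mu(S,0)=1$. If $E=\{a_1,\dots,a_N\}$, then adding the columns one at a time gives
$$Z(E)=\prod_{j=1}^N\Bigl(1+v\,\mu\bigl(\{a_1,\dots,a_{j-1}\},\langle a_j\rangle\bigr)\Bigr).\tag{9}$$

Suppose $W\ne0$. Choose $i$ such that $W$ is not contained in the hyperplane $H=\{y:y(i)=0\}$. For every subspace $W'\not\subseteq H$ and every $A\subseteq S^i$,
$$\dim\langle W',A\rangle=1+\dim\langle W'\cap H,A\rangle .$$
Split the numerator and denominator of $\mu(S,W)$ according to $B=A\cap E_i$, and divide both by $Z(S^i)$. This gives
$$\mu(S,W)=\frac{z\sum_{B\subseteq S\cap E_i}v^{|B|}\,\mu\bigl(S^i,\langle W,B\rangle\cap H\bigr)}{1+z\sum_{\varnothing\ne B\subseteq S\cap E_i}v^{|B|}\,\mu\bigl(S^i,\langle B\rangle\cap H\bigr)} .$$

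Every $\mu$ on the right is multiplied by $z$. So $\mu(S,W)\bmod z^t$ is determined by fewer than $2^{\Lambda+1}$ series of the same kind modulo $z^{t-1}$. The recursion has depth at most $t$, and hence $2^{O(\Lambda t)}$ nodes.

Each node needs only linear algebra over $\mathbb F_2$ and arithmetic with truncated series. By the definition of $\mu$ as a quotient, its first $t$ coefficients have bit length polynomial in $t$ and $N$. Formula (9) completes the computation. ∎

**Proof of Theorem 4.** Consider a class of inputs as in Lemma 10 for which $p(z)=Z(E)$ has no zero in a fixed disc $|z|\le r$. Fix $z_0$ with $\eta=|z_0|/r<1$.

We have $p(z)=\prod_j(1-z/\zeta_j)$, with at most $|E|$ factors and all $|\zeta_j|>r$. So the terms of degree at least $t$ in the Taylor series of $\log p$ contribute at most $|E|\eta^t/(1-\eta)$ in absolute value at $z_0$. This is below $\varepsilon/2$ for some $t=O(1+\log(|E|/\varepsilon))$. The terms of lower degree are determined by $p\bmod z^t$, which Lemma 10 computes in polynomial time. Exponentiating their sum to sufficient precision gives an FPTAS for $p(z_0)$.

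The required matrices can be found in polynomial time. For cuts, use Gomory–Hu trees [6]. For cycles, use Horton's algorithm [7] for a cycle basis of minimum total length. Such a basis also minimises the maximum length, as does a minimum-weight basis of any matroid.

Part 1 now follows from Theorem 1, with $v=-1$, $r=1/R(\Lambda)$ and $z_0=1/q$.

For part 2, let the rows be a basis of the cycle space whose members have size at most $\ell$. The rank function of the columns is $\operatorname{rk}B=|B|+k(E)-k(E\setminus B)$. Give each column the weight $v=q/(w-1)>0$. Substituting $A=E\setminus B$ in the definition of $Z_G$ gives
$$Z_G(q,w-1)=q^{k(E)}(w-1)^{|E|}\,Z(E)\big|_{z=1/q}.$$
By (1), each zero column contributes a factor $1+v$ and may be removed.

Apply Proposition 6 with $\rho=1$ and $\Gamma=(1+v)^\ell$. The hypothesis on $w$ gives
$$\Gamma<\mathrm e^{v\ell}\le\frac{q+1}2 .$$
Hence the zero-free radius $r=1/(2\Gamma-1)$ exceeds $z_0=1/q$, and the algorithm above applies. ∎

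## References

1. A. Barvinok, *Combinatorics and Complexity of Partition Functions*, Springer, 2016.
2. A. Barvinok and G. Regts, Weighted counting of solutions to sparse systems of equations, *Combin. Probab. Comput.* 28 (2019); arXiv:1706.05423.
3. F. Bencs and G. Regts, Improved bounds on the zeros of the chromatic polynomial of graphs and claw-free graphs, arXiv:2505.04366.
4. R. L. Dobrushin, Estimates of semi-invariants for the Ising model at low temperatures, *Amer. Math. Soc. Transl. Ser. 2* 177 (1996).
5. R. Fernández and A. Procacci, Regions without complex zeros for chromatic polynomials on graphs with bounded degree, *Combin. Probab. Comput.* 17 (2008).
6. R. E. Gomory and T. C. Hu, Multi-terminal network flows, *J. Soc. Indust. Appl. Math.* 9 (1961).
7. J. D. Horton, A polynomial-time algorithm to find the shortest cycle basis of a graph, *SIAM J. Comput.* 16 (1987).
8. J. Huijben, V. Patel and G. Regts, Sampling from the low temperature Potts model through a Markov chain on flows, *Random Structures Algorithms* 62 (2023).
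9. B. Jackson, Zeros of chromatic and flow polynomials of graphs, *J. Geom.* 76 (2003); arXiv:math/0205047.
10. B. Jackson, A. Procacci and A. D. Sokal, Complex zero-free regions at large $|q|$ for multivariate Tutte polynomials (alias Potts-model partition functions) with general complex edge weights, *J. Combin. Theory Ser. B* 103 (2013); arXiv:0810.4703.
11. B. Jackson and A. D. Sokal, Maxmaxflow and counting subgraphs, *Electron. J. Combin.* 17 (2010); arXiv:math/0703585.
12. M. Jenssen, V. Patel and G. Regts, Improved bounds for the zeros of the chromatic polynomial via Whitney's Broken Circuit Theorem, *J. Combin. Theory Ser. B* 169 (2024).
13. V. Patel and G. Regts, Deterministic polynomial-time approximation algorithms for partition functions and graph polynomials, *SIAM J. Comput.* 46 (2017).
14. G. F. Royle and A. D. Sokal, Linear bound in terms of maxmaxflow for the chromatic roots of series-parallel graphs, *SIAM J. Discrete Math.* 29 (2015); arXiv:1307.1721.
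15. A. D. Sokal, Bounds on the complex zeros of (di)chromatic polynomials and Potts-model partition functions, *Combin. Probab. Comput.* 10 (2001); arXiv:cond-mat/9904146.
16. A. D. Sokal, The multivariate Tutte polynomial (alias Potts model) for graphs and matroids, in *Surveys in Combinatorics 2005*, Cambridge University Press; arXiv:math/0503607.
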